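\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\de}{\delta}
\newcommand{\ep}{\varepsilon}
\newcommand{\ga}{\gamma}
\newcommand{\la}{\lambda}
\newcommand{\si}{\sigma}
\newcommand{\om}{\omega}
\newcommand{\De}{\Delta}
\newcommand{\La}{\Lambda}
\newcommand{\Om}{\Omega}
\newcommand{\RR}{\mathbb R}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\EE}{\mathbb E}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\nuB}{\nu_{\mathrm B}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\tr}{tr}
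\renewcommand\leq\leqslant
\renewcommand\geq\geqslant
\numberwithin{equation}{section}

\begin{document}

\title[Random waves on generic negatively curved surfaces]{Random wave limits and inverse localization on generic negatively curved surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, for a $C^\infty$-generic metric of negative curvature on a closed surface, there is a sequence of Laplace eigenfunctions which, observed at the scale of the wavelength around a random point, converges in law to Berry's Gaussian random wave. In particular these chaotic surfaces have the inverse localization property: their eigenfunctions approximate every solution of the Helmholtz equation on the plane. The number of nodal domains along the sequence is comparable to the eigenvalue, which is the largest order allowed by Courant's theorem. The proof combines a nonconcentration estimate for randomly perturbed metrics with a Jensen inequality of topological origin.
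\end{abstract}

\maketitle

\section{Introduction}

What a Laplace eigenfunction of large eigenvalue looks like at the scale of its wavelength is one of the basic questions of quantum chaos. In this paper we study it on a closed connected surface~$M$ of negative curvature, the standard model of a chaotic system.

Let $u$ be a real solution of $\De u+\la u=0$ on $(M,g)$, normalized so that the mean value of~$u^2$ is~1. Given $x\in M$ and a frame at~$x$, that is, a linear isometry $F:\RR^2\to T_xM$, set
\[
u_{x,F}(y):=u\big(\exp_x(Fy/\sqrt\la)\big)\,.
\]
Any limit of such functions as $\la\to\infty$ solves the Helmholtz equation
\begin{equation}\label{Helm}
\De w+w=0\qquad\text{on }\RR^2\,.
\end{equation}
Conversely, all the solutions of~\eqref{Helm} can be obtained from approximate eigenfunctions. Enciso, Garc\'\i a-Ruiz and Peralta-Salas~\cite{EGP} asked when they can be obtained from true eigenfunctions, and settled the case of flat tori. For chaotic systems, Berry's conjecture~\cite{Berry} predicts much more: if $(x,F)$ is chosen at random, $u_{x,F}$ should resemble the centered Gaussian field on~$\RR^2$ with covariance
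\[
\EE\, w(y)w(y')=\frac1{2\pi}\int_{|\xi|=1}e^{i\xi\cdot(y-y')}\,d\xi\,.
\]
We denote the law of this field by~$\nuB$. It is a probability measure on $C^\infty(\RR^2)$.

\begin{definition}\label{D.main}
The surface $(M,g)$ has the {\em inverse localization property}\/ if every real solution of~\eqref{Helm} is a limit in $C^\infty(\RR^2)$ of rescaled eigenfunctions $u_{x,F}$ whose eigenvalues tend to infinity. The {\em local law}~$\nu_u$ of an eigenfunction is the law of~$u_{x,F}$ when $(x,F)$ is uniformly distributed on the frame bundle.
\end{definition}

The base point is allowed to move along the sequence, as suggested in~\cite{EGP} for manifolds that are not homogeneous. The formulation of Berry's conjecture as the weak convergence $\nu_u\to\nuB$ is due to Abert, Bergeron and Le Masson~\cite{ABLM} and to Ingremeau~\cite{Ing}.

The known examples of either behavior come from large multiplicities in integrable systems. Inverse localization holds on round spheres and on arithmetic flat tori~\cite{EPT,EGP}, and Gaussian limits exist on the square torus~\cite{Bourgain,Ing}. To our knowledge, neither property has been established in the literature for any negatively curved manifold; see the discussion in~\cite{EGP2}. The closest results are those of Ingremeau--Rivera~\cite{IR} and Ingremeau--Vogel~\cite{IV1}, who obtain Gaussian limits in negative curvature for propagated Lagrangian states, which are not eigenfunctions.

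We can now state our results. Let $\cG$ be the set of smooth metrics of negative curvature on~$M$, with the $C^\infty$ topology. This is a Baire space, and we assume it is nonempty.

\begin{theorem}\label{T.main}
For every $g$ in a residual subset of~$\cG$ there is a sequence of eigenfunctions~$u_n$, with simple eigenvalues $\la_n\to\infty$, such that $\nu_{u_n}\to\nuB$. The same is true for a residual set of the negatively curved metrics in any conformal class.
\end{theorem}

This answers the question of~\cite{EGP} for generic negatively curved surfaces, in a strong form:

\begin{theorem}\label{T.IL}
Let $g$ and $u_n$ be as in Theorem~\ref{T.main}. For any real solution~$w$ of~\eqref{Helm}, any ball~$B$, any integer~$l$ and any $\ep>0$, the set of $(x,F)$ such that
\[
\|(u_n)_{x,F}-w\|_{C^l(B)}<\ep
\]
has measure bounded away from zero as $n\to\infty$. In particular, $(M,g)$ has the inverse localization property.
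\end{theorem}

Another consequence is that $u_n$ has at least $c\la_n$ nodal domains (Theorem~\ref{T.nodal}). The earlier results we know of that give an unbounded nodal count in negative curvature, such as~\cite{GRS,JZ}, use a reflection symmetry. We stress that Theorem~\ref{T.main} is not the whole of Berry's conjecture. We make no claim about the density of the sequence~$\la_n$ in the spectrum, nor about any particular metric.

The proof has two parts. First we perturb the metric at random, by an amount that is small in any given $C^l$~norm, and show that eigenfunctions cannot concentrate on sparse families of geodesic tubes. The perturbation is of the kind used in~\cite{IV1,IV2,Moy}, and the underlying dispersive bound goes back to~\cite{Ana}. The delicate point is to handle more than $1/r$ tubes of width~$r$. We do this by splitting them into small groups, an idea familiar from the study of restricted isometries~\cite{DKWB}. As a result, an eigenfunction is locally a sum of many small waves traveling in different directions.

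These waves need not be independent, and the second part supplies a substitute for independence. We construct a functional that detects deviations from Gaussianity and is convex except in a bounded number of directions. A further small deformation of the metric, with many parameters, produces a family of nearly orthogonal eigenfunctions. A Borsuk--Ulam argument then shows that one of them obeys Jensen's inequality for this functional.

Sections~\ref{S.dyn} and~\ref{S.packets} collect the facts about the geodesic flow and about wave packets that we need. The nonconcentration estimate is proved in Section~\ref{S.tubes}, the functional is built in Section~\ref{S.functional}, and the topological argument is given in Section~\ref{S.Jensen}. Theorem~\ref{T.main} is proved in Section~\ref{S.proof}. Section~\ref{S.appl} contains the proof of Theorem~\ref{T.IL} and the applications to nodal sets.

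\section{The geodesic flow}\label{S.dyn}

We fix $g\in\cG$. Let $\phi^t$ be its geodesic flow on the unit tangent bundle~$SM$, and let $|E|$ be the normalized Liouville measure of $E\subset SM$. The area measure~$dx$ is normalized too, and functions on~$M$ are also regarded as functions on~$SM$.

A {\em tube of width}~$r$ is a set
\[
\cT(v,r):=\{w\in SM:\dist(w,\phi^tv)\leq r\text{ for some }|t|\leq1\}\,.
\]
If $r$ and~1 are replaced by $Cr$ and~$C$, we speak of an {\em enlarged tube}\/ of width~$r$. It has measure $O(r^2)$ and is covered by $O(1)$ tubes of width~$r$. Using flow boxes, we fix for each small~$r$ a cover of~$SM$ by $O(r^{-2})$ tubes $\cT(v_c,r)$ with bounded overlap, and a partition of~$SM$ into {\em cells}\/ $c\subset\cT(v_c,r)$. A tube of width~$r$ meets $O(1)$ cells.

Let $J_t(v)\geq e^{c|t|}$ be the growth factor between times $0$ and~$t$ of the unstable Jacobi field along the orbit of~$v$ if $t\geq0$, and of the stable one if $t<0$. For a small fixed~$\ep_0$ and an interval~$I$, let
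\[
B_I(v):=\{w:\dist(\phi^tw,\phi^tv)\leq\ep_0\text{ for all }t\in I\}\,.
\]
We use the following standard facts~\cite{BR,FH}. The function $J_{b-a}\circ\phi^a$ varies by a bounded factor on $B_{[a,b]}(v)$, and
\begin{equation}\label{vol}
|B_{[a,b]}(v)|\asymp J_{b-a}(\phi^av)^{-1}\,.
\end{equation}
The same holds for the radii $\ep_0/2$ and $2\ep_0$. Moreover, if $w\in B_{[t-L,t+L]}(v)$, then
\begin{equation}\label{close}
\phi^tw\in\cT(\phi^tv,Ce^{-cL})\,.
\end{equation}

\begin{lemma}\label{L.dyn}
{\rm(i)} Let $I_1,\dots,I_n$ be disjoint intervals, $E_i\subset SM$, and $\widehat E_i:=\bigcup_{v\in E_i}B_{I_i}(v)$. Then $|\bigcap E_i|\leq C^n\prod|\widehat E_i|$.

{\rm(ii)} Let $\cT$ be an enlarged tube of width~$r$ around~$v$, let $t\in\RR$, and let $\rho\leq\rho'$ be small. If $rJ_t(v)\leq\rho'$, then $\phi^t\cT$ lies in an enlarged tube of width~$\rho'$ around~$\phi^tv$. If $rJ_t(v)>\rho'$, then $|\cT\cap\phi^{-t}\cT'|\lesssim r^2\rho/\rho'$ for every tube~$\cT'$ of width~$\rho$.
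\end{lemma}

\begin{proof}
(i) Filling the gaps with intervals to which we attach the set~$SM$, we may assume that the $I_i$ are adjacent. Let $Z_i\subset E_i$ be a maximal set that is $\ep_0$-separated over~$I_i$. The balls $B_{I_i}(z)$, $z\in Z_i$, cover~$E_i$. Those of half the radius are disjoint, so $\sum_z|B_{I_i}(z)|\lesssim|\widehat E_i|$. A nonempty set $\bigcap B_{I_i}(z_i)$ lies in a ball of radius~$2\ep_0$ for the interval $\bigcup I_i$, so by~\eqref{vol} its measure is at most $C^n\prod|B_{I_i}(z_i)|$. Now sum over the~$z_i$.

(ii) By symmetry, assume $t\geq0$. Foliate a slightly larger tube by strong unstable arcs of length $\asymp r$. By bounded distortion, their images have length $\lesssim\rho'$ in the first case. Since stable arcs contract, the first claim follows from the local product structure. In the second case the images can be cut into pieces of length $\asymp\rho'$. Each piece is uniformly transverse to the flow, so it meets~$\cT'$ in length $O(\rho)$. We conclude by bounded distortion and the absolute continuity of the foliation.
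\end{proof}

\section{Wave packets and random conformal factors}\label{S.packets}

Let $h^{-2}$ be the $j$-th eigenvalue of~$g$. All limits are taken as $j\to\infty$, that is, as $h\to0$. We fix a small $\de>0$ and set $T:=\kappa\log(1/h)$, where $\kappa>0$ is so small that the finitely many factors $e^{CT}$ that appear below are less than $h^{-\de/1000}$. We also fix an integer~$K\geq10$ such that $Ce^{-cKT}\leq h$, with the constants of Section~\ref{S.dyn}.

Let $\{V_a\}$ be a partition of unity on~$M$ made of $O(h^{-2\de})$ nonnegative functions, with supports of diameter at most~$h^\de$ and bounded overlap, and with $\|V_a\|_{C^n}\lesssim_n h^{-n\de}$. Let $\om_a$ be independent random variables with a common Schwartz density whose Fourier transform is supported in $[-1,1]$. We put
\[
W:=h^{-3\de}\sum_a\om_aV_a\,.
\]
With probability $1-O(h^\infty)$ one has $\max|\om_a|\leq h^{-\de}$, and hence $\|W\|_{C^n}\lesssim_n h^{-(n+4)\de}$. We assume this whenever we speak of eigenfunctions.

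For each~$N$, choose geometrically distinct closed geodesics $\Gamma_0,\dots,\Gamma_{2N}$ and functions $Y_1,\dots,Y_{2N}\in C^\infty(M)$ such that $\int_{\Gamma_b}Y_a$ is~1 if $a=b$ and 0~otherwise. For $s\in\RR^{2N}$ with $|s|\leq1$, set
\[
Y_s:=\sum_a s_aY_a\,,\qquad g_s:=(1+hW+hY_s)\,g\,.
\]
The integer $N$ is always fixed as $h\to0$. Let $\La_s^2$ be the $j$-th eigenvalue of~$g_s$ and $\cU_s$ its real eigenspace. Norms are those of $L^2(M,g)$. By the min-max principle, $|\La_s-h^{-1}|\lesssim h^{-4\de}$ and $|\La_s-\La_{s'}|\leq C_N|s-s'|$.

Let $P:=\sqrt{-\De_g}$. A unit vector $u\in\cU_s$ satisfies $(P-\La_s)u=h\La_s^2(P+\La_s)^{-1}(W+Y_s)u$. Since $[P,W]=O(h^{-C\de})$, it follows that
\begin{equation}\label{half}
\big(P-\La_s-\tfrac12(W+Y_s)\big)u=O(h^{1/2})\,.
\end{equation}

Next we introduce wave packets. Take a partition of unity $\sum\psi_i^2=1$ adapted to balls of radius~$h^{1/2}$, and expand each $\psi_iu$ in Fourier series in normal coordinates. This yields a Parseval frame $\{e_b\}$ of $L^2(M)$. Each $e_b$ is a smooth bump of height $O(h^{-1/2})$ on one of the balls, multiplied by $e^{i\xi_b\cdot y/h}$ with $\xi_b\in h^{1/2}\ZZ^2$. Let $v_b\in SM$ be the direction of~$\xi_b$ at the center of the ball.

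Given $0<\eta<\de/10$, let $\cB$ be the set of indices with $||\xi_b|-1|\leq h^{1/2-\eta}$. It has at most $h^{-2}$ elements, of which $O(h^{-7\eta})$ have $v_b$ in a given ball of radius $Ch^{1/2-2\eta}$. For a unit vector $u\in\cU_s$ we write
\[
f_b:=\langle u,e_b\rangle\,,\qquad \mu_u:=\sum_{b\in\cB}|f_b|^2\de_{v_b}\,.
\]
As $\|(P-h^{-1})u\|=o(h^{-1/2})$, we have $u=\sum_{b\in\cB}f_be_b+o(1)$, and changing~$\eta$ only changes $\mu_u$ by $o(1)$ in total variation. The weak limits of~$\mu_u$ are the usual semiclassical measures~\cite{Zw}.

\begin{lemma}\label{L.packets}
For $|t|\leq T$, the function $e^{-itP}e_b$ is microlocalized, up to $O(h^\infty)$, within distance $h^{1/2-\de}$ of~$\phi^tv_b$. Furthermore, $\langle e^{-iTP}e_b,e_{b'}\rangle=a_{b'b}+O(h^\infty)$, where:
\begin{enumerate}
\item $|a_{b'b}|\lesssim h^{-\eta}J_T(v_b)^{-1/2}$.
\item Call $\pi=(b_0,\dots,b_d)$ a {\em path} if $a_\pi:=\prod a_{b_{n+1}b_n}\neq0$. For fixed~$d$, every path has a vector $v_\pi\in SM$ with $\dist(\phi^{nT}v_\pi,v_{b_n})\leq h^{1/2-2\eta}$ for all~$n$.
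\end{enumerate}
\end{lemma}

\begin{proof}
Put $\rho:=h^{1/2-\eta}$. The packet $e_b$ is microlocalized in a ball of radius~$\rho$, and the $\rho$-neighborhood of any set admits a cutoff in the symbol class $S_{1/2-\eta}$ with uniform bounds. We apply Egorov's theorem in this class~\cite[Section~3]{DG} over $O(T)$ successive time intervals of length at most~1. It shows that $e^{-itP}e_b$ is microlocalized at the endpoints of the $O(\rho)$-pseudo-orbits that start at~$v_b$. This gives the first claim. We set $a_{b'b}:=0$ unless such a pseudo-orbit joins $v_b$ to~$v_{b'}$ in time~$T$. Then (2) is the shadowing lemma, the accumulated time shift being $O(dT\rho)$.

For (1), we may insert a smooth spectral cutoff to $|P-h^{-1}|\lesssim h^{-1/2-\eta}$ and lift to the universal cover. By the first claim, which also holds there, only one lift of~$e_{b'}$ contributes. The Hadamard parametrix for times $O(T)$~\cite{Berard} bounds the kernel of the truncated propagator between the two supports by
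\[
Ch^{-1/2}h^{-1/2-\eta}\big(\Theta^{-1/2}+he^{CT}\big)\,.
\]
Here $\Theta\asymp J_T(v_b)$ is the area density in geodesic polar coordinates. Since $\|e_b\|_{L^1}\lesssim h^{1/2}$, (1) follows.
\end{proof}

The coefficients $a_{b'b}$ do not depend on the perturbation. The latter only enters through the phases of the matrix
\[
(U_s)_{b'b}:=a_{b'b}\exp\Big(\frac i2\int_0^T(W+Y_s)(\phi^tv_b)\,dt\Big)\,,
\]
whose norm on $\ell^2(\cB)$ is at most $1+O(h^\infty)$.

\begin{lemma}\label{L.model}
If $u\in\cU_s$ is a unit vector, then $U_sf=e^{-iT\La_s}f+o(1)$. Moreover, uniformly in $|t|\leq T$ and $S\subset SM$,
\begin{equation}\label{inv}
\mu_u(S)\leq\mu_u\big(\{v:\dist(v,\phi^tS)\leq h^{1/3}\}\big)+o(1)\,.
\end{equation}
\end{lemma}

\begin{proof}
Write $V:=\frac12(W+Y_s)$ and
\[
u(t):=\sum_{b\in\cB} f_b\exp\Big(i\int_0^tV(\phi^{t'}v_b)\,dt'\Big)e^{-it(P-\La_s)}e_b\,.
\]
Then $\partial_tu(t)+i(P-\La_s-V)u(t)$ is a combination, with coefficients of modulus~$|f_b|$, of the functions $(V-V(\phi^tv_b))e^{-itP}e_b$. Each of them has norm $O(h^{1/2-6\de})$ and is $O(h^\infty)$ outside a ball of radius $h^{1/2-\de}$. As the flow preserves volume, a point of~$M$ lies in $O(h^{-1/2-3\de})$ of these balls. The combination is therefore $O(h^{1/4-8\de})$. By Duhamel's formula and~\eqref{half}, $u(t)=u+o(1)$ for $|t|\leq T$.

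Taking the coefficients of $u(T)$ gives the first claim. The coefficients of $u(-t)$ located in~$S$ are obtained, up to $O(h^\infty)$, by applying a contraction to those of~$u$ located near~$\phi^tS$. This gives~\eqref{inv}.
\end{proof}

\section{Nonconcentration on sparse families of tubes}\label{S.tubes}

This section is devoted to the following result.

\begin{theorem}\label{T.tubes}
One can choose $\ga\in(0,\frac12)$ and the values $\om_a=\om_a(h)$ so that the following holds for every~$N$ and every sequence of unit vectors $u\in\cU_s$, with $s=s(h)$.
\begin{enumerate}
\item $\mu_u$ converges to the Liouville measure.
\item Let $\ep,\be>0$. If $S=S(h)$ is the union, over dyadic $r\in[h^{1/2-\be},r_0]$, of at most $r^{-1-\ga}$ tubes of each width~$r$, then $\limsup\mu_u(S)\leq\ep$. Here $r_0>0$ only depends on $\ep$ and~$g$.
\end{enumerate}
\end{theorem}

\subsection{A moment estimate}

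For $1\leq i\leq8$ put $\rho_i:=h^{\de/2^i}$. We write $v\sim_iw$ if $\dist(v,\pm\phi^tw)\leq\rho_i$ for some sign and some $|t|\leq4^iT$, and the same is true with $v$ and~$w$ exchanged. By the choice of~$\kappa$, a chain of at most four relations~$\sim_i$ implies~$\sim_{i+1}$. The set $\{v:v\sim_iw\}$ is covered by $O(T)$ tubes of width~$\rho_i$.

Fix $\be>0$, take $\eta<\be/2$, and consider the cells of a dyadic width $r\in[h^{1/2-\be},h^\be]$. An integer~$n$ is {\em forced}\/ for the cell~$c$ if $rJ_{nT}(v_c)\leq\rho_3$, which implies $|n|<K$. By Lemma~\ref{L.dyn}, at these times the cell has not yet spread:
\begin{equation}\label{forced}
\phi^{nT}w\sim_4\phi^{nT}v_c\qquad\text{for all }w\in\cT(v_c,2r)\,.
\end{equation}
Let $F(c):=\{\phi^{nT}v_c:n\text{ forced}\}$. Two cells $c,c'$ are {\em $i$-linked}\/ if $z\sim_iz'$ for some $z\in F(c)$ and $z'\in F(c')$.

We also fix integers $k,R\geq1$ and $n_0,\dots,n_k\in\{10K,20K,\dots,10KR\}$, a parameter~$s$, and two indices $b,b'\in\cB$. If $A$ is a union of cells, $1_A$ denotes the projection of $\ell^2(\cB)$ onto the indices located in~$A$. Let $X(A_1,\dots,A_k)$ be the $(b',b)$ entry of the matrix
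\begin{equation}\label{word}
U_s^{n_k}1_{A_k}U_s^{n_{k-1}}\cdots1_{A_1}U_s^{n_0}\,.
\end{equation}
It is a sum over the paths from $b$ to~$b'$ with $d:=\sum n_i$ steps that visit~$A_i$ at step $t_i:=n_0+\dots+n_{i-1}$.

An {\em array}~$\mathbf c$ is a table of cells with $q$~rows and $k$~columns, and $X_{\mathbf c}$ is the product of the values of~$X$ on its rows. Given $D\geq1$ and $0\leq\theta\leq1$, the array is {\em $(D,\theta)$-light}\/ if one can delete at most $\theta kq$ entries so that each remaining entry is 5-linked to at most~$D$ remaining entries. Finally, $\ell$~is the largest power of~2 not exceeding $h^{-\de/(10^5K)}$.

\begin{lemma}\label{L.moment}
Let $\eta$ be small enough in terms of $k,R,\be$, and let $q\leq\ell^3$. For any family~$\cC$ of $(D,\theta)$-light arrays and small~$h$,
\[
\EE\Big|\sum_{\mathbf c\in\cC}X_{\mathbf c}\Big|^2\leq\#\cC\,\big[h^{-1}(r^2D^{3K}q^{6K\theta})^k\big]^q\,.
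\]
\end{lemma}

It will be essential that this bound does not involve~$R$.

\begin{proof}
We write $A\preceq B$ if $A\leq(h^{-C\eta}T^C)^qB$, where $C$ may depend on~$d$ but not on~$\eta$. The sum in the statement runs over $q$-tuples $\Pi=(\pi_1,\dots,\pi_q)$ of paths from $b$ to~$b'$, each term having modulus $|a_\Pi|:=\prod|a_{\pi_i}|$. The {\em blocks}\/ of~$\Pi$ are the $Q:=qd\leq\ell^4$ labeled vectors $\phi^{nT}v_{\pi_i}$, $0\leq n<d$.

We shall use twice that
\begin{equation}\label{few}
\text{each $v$ lies in $B_{[0,dT]}(v_\pi)$ for at most $h^{-C\eta}$ paths $\pi$ from $b$ to $b'$.}
\end{equation}
Indeed, the geodesics of two such paths have lifts to the universal cover whose endpoints are $O(h^{1/2-2\eta})$ apart. By convexity they stay that close throughout, which leaves $O(h^{-7\eta})$ choices for each index of the path.

\smallskip\noindent{\em Step 1: Orthogonality.} Let $\mathfrak m_\Pi$ be the sum of the length measures of the $Q$ geodesic arcs of length~$T$ in~$M$ that issue from the indices of the paths. These arcs are $h^{1/3}$-close to those issuing from the blocks. The random part of the phase of the term~$\Pi$ is $\frac12h^{-3\de}\sum_a\om_a\mathfrak m_\Pi(V_a)$. Hence two terms are orthogonal unless
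\[
|\mathfrak m_\Pi(V_a)-\mathfrak m_{\Pi'}(V_a)|\leq2h^{3\de}\qquad\text{for all }a\,,
\]
in which case we call them partners. Consequently,
\begin{equation}\label{Schur}
\EE\Big|\sum_{\mathbf c\in\cC}X_{\mathbf c}\Big|^2\leq\sum_\Pi|a_\Pi|^2\,\#\{\text{partners of }\Pi\}\,.
\end{equation}

We claim that if $\Pi'$ is a partner of~$\Pi$, there is a bijection~$\iota$ from the blocks of~$\Pi'$ to those of~$\Pi$ with $\iota(z)\sim_1z$. If $z\not\sim_1z'$, their arcs make an angle at least $\rho_1e^{-CT}$ wherever they are $O(h^\de)$-close. So one of them spends a length at most $h^{\de/3}$ in the $h^\de$-neighborhood of the other. Take any $n'$ blocks of~$\Pi'$, and let $n$ be the number of blocks of~$\Pi$ that are $\sim_1$-related to one of them. Summing over the~$V_a$ whose supports meet the $n'$ arcs, we get
\[
Tn'\leq Tn+Q^2h^{\de/3}+O(h^\de)=Tn+o(1)\,.
\]
Thus $n'\leq n$, and the claim follows from Hall's marriage theorem.

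\smallskip\noindent{\em Step 2: Counting partners.} Let $\Pi$ have array~$\mathbf c$. The $n$-th block of a path is {\em forced}\/ if, for some~$i$, $n-t_i$ is forced for the $i$-th cell of its row. There are at most $3K$ forced blocks per entry of~$\mathbf c$. The first $K$ and last~$K$ blocks of a path are {\em terminal}. The remaining blocks are {\em free}. A free block is {\em exposed}\/ if it is $\sim_2$-related to a block of another path of~$\Pi$. Let $m$ be the number of exposed blocks.

Call a block bad if it is terminal, exposed, or forced by a deleted entry, and good otherwise. There are at most $2Kq+3K\theta kq+m$ bad blocks. A good free block is $\sim_2$-related to at most $d$~blocks. A good forced block is $\sim_2$-related to at most $d+3KD$ good blocks, because any such block in another path must be forced, and the two entries are then 5-linked by~\eqref{forced}.

Consecutive blocks of a path of~$\Pi'$ have $\sim_2$-related images under~$\iota$. Therefore $\iota$, as a bijection between labels, is determined by the images of the $q$ initial blocks and a partial injective successor map on the blocks of~$\Pi$ that respects~$\sim_2$. To specify the latter, it suffices to give the successor and the predecessor of each bad block, and the successor of each good block when it is good. The number of possible~$\iota$ is thus
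\begin{equation}\label{count}
\preceq Q^{(4K+1)q+2m}(D^{3K}q^{6K\theta})^{kq}\,.
\end{equation}
Given~$\iota$, record for each block~$z$ the sign and, with accuracy $\ep_0/4$, the time shift in the relation $z\sim_1\iota(z)$. There are $O(T)$ choices per block, and they determine the orbits of~$\Pi'$ up to a distance~$\ep_0$. By~\eqref{few}, the number of partners of~$\Pi$ also obeys the bound~\eqref{count}.

\smallskip\noindent{\em Step 3: Exposed blocks are rare.} By Lemma~\ref{L.packets}, \eqref{vol} and~\eqref{few}, any set of paths from $b$ to~$b'$ satisfies
\[
\sum_\pi|a_\pi|^2\leq h^{-C\eta}\Big|\bigcup_\pi B_{[0,dT]}(v_\pi)\Big|\,.
\]
Apply this to the paths that visit $k$ given cells and for which each of $m'$ given free blocks is $\sim_2$-related to one of $Q$ given vectors. Select at least $m'/(10K)$ of these blocks, any two being at least $10K$ steps apart. Place a time window of radius~$KT$ around each visit and each selected block. A window meets at most one other window, which is of the other kind, and in that case we merge the two.

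By~\eqref{close}, passing to the neighborhoods $B_I$ only replaces the tubes in our constraints by enlarged tubes. In Lemma~\ref{L.dyn}(i), an isolated visit therefore contributes $O(r^2)$, and an isolated block contributes $O(QT\rho_2^2)\leq\rho_4$. Since the selected blocks are not forced, Lemma~\ref{L.dyn}(ii) shows that a merged window contributes $O(r^2QT\rho_2/\rho_3)\leq r^2\rho_4$. Hence
\begin{equation}\label{onepath}
\sum_\pi|a_\pi|^2\leq h^{-C\eta}r^{2k}\rho_4^{m'/(10K)}\,.
\end{equation}

If $\Pi$ has $m$ exposed blocks, a random bipartition shows that there is a set~$I$ of rows such that at least $m/4$ free blocks in rows of~$I$ are $\sim_2$-related to blocks in rows outside~$I$. There are at most $2^{q+Q}$ choices for $I$ and for the labels of these blocks. We use~\eqref{onepath} to sum first over the paths in~$I$, and then, with $m'=0$, over the others. For given $\mathbf c$ and~$m$ this yields
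\[
\sum_\Pi|a_\Pi|^2\preceq r^{2kq}\rho_4^{m/(40K)}\,.
\]
Our choice of~$\ell$ ensures that $Q^2\rho_4^{1/(40K)}\leq1$ and $Q^{4K+1}\leq h^{-\de}$. The lemma now follows from \eqref{Schur} and~\eqref{count} if $\eta$ is small.
\end{proof}

\subsection{Tubes of a single width}

Set $\ga_1:=1/(576K^2)$.

\begin{lemma}\label{L.single}
The values $\om_a(h)$ can be chosen so that, for all~$N$, all $\be>0$ and all sequences of unit vectors $u\in\cU_s$, one has $\mu_u(S)\to0$ whenever $S$ is covered by
\begin{enumerate}
\item[(a)] $O(h^\be/r)$ tubes of width $r\in[h^{1/2-\be},h^\be]$, or
\item[(b)] $O(h^\be\ell^2)$ tubes of width $r=1/\ell$, or
\item[(c)] $O(\ell^{\ga_1}/r)$ tubes of width $r\in[h^{1/2-\be},1/\ell]$.
\end{enumerate}
\end{lemma}

\begin{proof}
We may assume that $r$ is dyadic and replace $S$ by a union~$A$ of a comparable number $\#A$ of cells. We first show that $\mu_u(A)\to0$ provided that, for some~$k$ and for every~$R$, all the matrices~\eqref{word} with $A_i=A$ have norm $o(1)$. The argument is that of Fej\'er's inequality for nilpotent operators, cf.~\cite{HH}.

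Let $Z:=(e^{iT\La_s}U_s)^{10K}$, and pass to an ultraproduct of the spaces $\ell^2(\cB)$ so that the errors $o(1)$ disappear. Then $Z$ is a contraction fixing the unit vector~$f$. The Fej\'er sum
\[
H:=1+\sum_{0<i<R}\Big(1-\frac iR\Big)(Z^i+Z^{*i})
\]
is nonnegative and $Hf=Rf$, so $\|1_AH1_A\|\geq R\|1_Af\|^2$. On the range of~$1_A$ we have $1_AH1_A=1+\mathsf N+\mathsf N^*$ with $\mathsf N^{k+1}=0$. Decompose this space orthogonally along the flag $\ker\mathsf N^i$. Then $1_AH1_A$ is a nonnegative matrix with at most $k+1$ diagonal blocks, all equal to the identity, so its norm is at most $k+1$. Thus $\limsup\mu_u(A)\leq(k+1)/R$ for every~$R$, as claimed.

The norm of~\eqref{word} is at most $h^{-2}$ times its largest entry. Since $\|U_s-U_{s'}\|\lesssim T|s-s'|$, it is enough to consider $s$ in a $T^{-2}$-net. Each of the three bounds below holds with probability $1-o(1)$ simultaneously for all such~$s$, all $b,b',r,n_i$ and all the sets involved. A diagonal argument over $N,k,R$ and rational~$\be$ then gives the choice of~$\om_a(h)$.

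(a) A single array is $(kq,0)$-light. Apply Lemma~\ref{L.moment} with $q=k+2$ equal rows, and then Markov's inequality. As there are at most $h^{-1}$ cells, we obtain
\begin{equation}\label{flat}
|X(c_1,\dots,c_k)|\leq h^{-2}r^k\qquad\text{for all cells }c_i\,.
\end{equation}
So the norm of~\eqref{word} is $O(h^{\be k-4})$, which is $o(1)$ for large~$k$.

(b) Here $r>\rho_3$, so no time is forced and every array is $(1,0)$-light. With $q=\ell^3$, Lemma~\ref{L.moment} gives $|X(A,\dots,A)|\leq h^{-2}(\ell^{-2}\#A)^{k/2}$ except with probability~$h^{3q}$. There are only $2^{O(\ell^2)}$ sets~$A$, and we conclude as before.

(c) A {\em group}\/ is a union of at most $\ell$ cells, no two of which are 6-linked. We claim that
\begin{equation}\label{groups}
|X(A_1,\dots,A_k)|\leq h^{-3}(\ell^{1-2\ga_1}r)^k\qquad\text{for all groups }A_i\,.
\end{equation}
Take $q:=k\ell$, $D:=\ell^{1/(12K)}$ and $\theta:=1/(24K)$, and expand $X(A_1,\dots,A_k)^q$ as a sum over arrays. Call an entry repeated if its cell occurs more than $D$ times in its column.

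A column contains at most $q/D$ distinct repeated cells. Hence the number of arrays with more than $\theta kq$ repeated entries is at most $2^{k\ell+kq}\ell^{kq}(k/D)^{\theta kq}$. By~\eqref{flat}, they contribute at most $[h^{-2}(C\ell^{1-2\ga_1}r)^k]^q$.

The other arrays are $(3KkD,\theta)$-light. Indeed, two cells that are 5-linked to~$c$ through the same element of~$F(c)$ are 6-linked, so $c$ is 5-linked to at most $3K$ cells of each group. By Lemma~\ref{L.moment}, these arrays contribute at most $[h^{-2}(C\ell^{3/4}r)^k]^q$, except with probability~$h^{3q}$. There are at most $h^{-2q}$ choices of the groups, so \eqref{groups} follows.

Now let $\Sigma:=C\ell^{\ga_1}/r\geq\max(\#A,\ell)$. Call a cell of~$A$ crowded if it is 6-linked to more than $\Sigma/\ell$ cells of~$A$. By greedy coloring, the union~$A'$ of the other cells splits into at most $3\Sigma/\ell$ groups. By~\eqref{groups}, $|X(A',\dots,A')|\lesssim h^{-3}\ell^{-\ga_1k}$. Taking $k$ large, we get $\mu_u(A')\to0$.

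If $c$ is crowded, some $z=\phi^{nT}v_c\in F(c)$ satisfies $z\sim_6z'$ for at least $\Sigma/(3K\ell)$ of the at most $3K\Sigma$ pairs $(c',z')$ with $c'\subset A$ and $z'\in F(c')$. Take a maximal family of such vectors~$z_i$ whose sets of pairs are disjoint. It has $O(\ell)$ members, and each $z$ as above satisfies $z\sim_7z_i$ for some~$i$. By~\eqref{forced}, every index reached from~$c$ in $n$ steps (backwards if $n<0$) is then located in a fixed union~$S'$ of $O(\ell T)$ tubes of width~$\rho_8$. Up to a phase and an error $o(1)$, $f$~is fixed by $U_s$ and hence by~$U_s^*$. Summing over~$n$, we see that the crowded cells have mass at most $3K\mu_u(S')+o(1)$. This tends to zero by~(a).
\end{proof}

\subsection{Proof of Theorem~\ref{T.tubes}}

Let $T_1\leq T$ be an integer comparable to $\log\ell$ such that $\phi^t$ is $\ell^{1/4}$-Lipschitz for $|t|\leq T_1$.

Given a Lipschitz function~$a$ on~$SM$, let $\Om_\ep$ be the set where its time average over $[0,T_1]$ differs from its Liouville average by more than~$\ep$. The large deviation bound for Anosov flows~\cite{Kifer} gives $|\Om_\ep|\leq e^{-c_\ep T_1}$. The tubes of width~$1/\ell$ that meet $\Om_{2\ep}$ lie in~$\Om_\ep$, so $\mu_u(\Om_{2\ep})\to0$ by Lemma~\ref{L.single}(b). Applying~\eqref{inv} to the superlevel sets of $\pm a\circ\phi^t$, we get $\mu_u(a\circ\phi^t)=\mu_u(a)+o(1)$. This proves~(1).

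For (2), choose $\ga$ so that $h^{-\ga}\leq\ell^{\ga_1/2}$. Split the widths $r\leq1/\ell$ into $O(1)$ ranges $[r',r'']$ with $r''/r'\leq\ell^{\ga_1/2}$. Each range accounts for $O(\ell^{\ga_1}/r'')$ tubes, which have mass $o(1)$ by Lemma~\ref{L.single}(c). The tubes with $1/\ell\leq r\leq\ell^{-1/2}$ are covered by $O(\ell^{7/4})$ tubes of width~$1/\ell$, so they have mass $o(1)$ by~(b).

Suppose that the remaining tubes have mass at least~$\ep$ along a subsequence. Enlarge them, and let $\Om$ be the set of vectors whose orbit lies in one of them for at least $\ep T_1/2$ integer times in $[1,T_1]$. By~\eqref{inv}, $\mu_u(\Om)\geq\ep/2-o(1)$. The tubes of width $1/\ell$ that meet~$\Om$ lie in a set~$\Om'$ defined in the same way with a further enlargement.

Given $v\in\Om'$, attach to each visit to a tube of width~$r$ the time window of radius $C_1\log(1/r)$ around it, with $C_1$ large. By Vitali's lemma we can select disjoint windows of total length at least $\ep T_1/6$, so the corresponding widths satisfy $\prod r_i^{1/4}\leq e^{-c\ep T_1}$. By~\eqref{close} and Lemma~\ref{L.dyn}(i), the vectors with a given selection of times and widths have measure at most $\prod Cr_i^{1/2}$. Summing over the selections,
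\[
|\Om'|\leq e^{-c\ep T_1}\Big(1+C\sum_{r\leq r_0}r^{1/4}\Big)^{T_1}\leq e^{-c\ep T_1/2}
\]
if $r_0$ is small. Then $\mu_u(\Om)\to0$ by Lemma~\ref{L.single}(b), a contradiction. \qed

\medskip

From now on $W$ is fixed as in Theorem~\ref{T.tubes}. A first consequence is that the eigenspaces $\cU_s$ are very sensitive to~$s$.

\begin{corollary}\label{C.orth}
For each $N$ there is $\varrho_N>0$ with the following property. If $s(h)\to s$ and $s'(h)\to s'$, with $s\neq s'$ and $|s|,|s'|\leq\varrho_N$, then $\langle u,u'\rangle\to0$ for any unit vectors $u\in\cU_{s(h)}$ and $u'\in\cU_{s'(h)}$.
\end{corollary}

\begin{proof}
Along a subsequence, $\La_{s'(h)}-\La_{s(h)}$ tends to some~$c$ with $|c|\leq2C_N\varrho_N$, and $\langle\Op(a)u,u'\rangle$ converges for every compactly supported symbol~$a$. By Theorem~\ref{T.tubes}(1) and the Cauchy--Schwarz inequality, the limit is a complex measure with a bounded density~$F$ with respect to the Liouville measure.

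Let $\mathsf X$ generate the geodesic flow. Since $[P-\frac12W,\Op(a)]=-i\Op(\mathsf Xa)+o(1)$, Equation~\eqref{half} yields
\[
i\mathsf XF=\big(c+\tfrac12Y_{s'-s}\big)F\,.
\]
By ergodicity $|F|$ is constant. If it is not zero, we can apply the measurable Liv\v sic theorem~\cite{Walkden}: a measurable circle-valued solution of a smooth cohomological equation over this flow coincides almost everywhere with a continuous one. So the integral of $c+\frac12Y_{s'-s}$ over every closed geodesic lies in $2\pi\ZZ$. If $\varrho_N$ is small, $\Gamma_0$ gives $c=0$, and the other $\Gamma_b$ give $s=s'$. Hence $F=0$.
\end{proof}

\section{An almost convex functional}\label{S.functional}

We say that a sequence of unit vectors $u\in\cU_s$ is {\em admissible}\/ if $N$ is fixed and $s=s(h)\to0$. With $g_0$ and $\La_0$ corresponding to $s=0$, we then have
\begin{equation}\label{quasi}
\|(\De_{g_0}+\La_0^2)u\|=o(h^{-1})\,.
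\end{equation}

Fix a smooth partition of unity on~$M$, each of whose members~$\psi$ is supported in a small disk~$D$ of an isothermal chart. Let $\nu'_u$ be the law of $u_x:=u_{x,F}$, computed in the metric~$g_s$, when the pair $(\psi,x)$ has distribution $\psi(x)\,dx$ and $F$ is the normalized coordinate frame of the chart. A {\em test function}\/ is a finite sum
\[
G(w)=\sum_i\al_i\cos\big(L_i(w)+\vartheta_i\big)\,,\qquad\al_i\geq0\,,
\]
where each $L_i$ is a real linear combination of point evaluations. Test functions form a vector space.

\begin{theorem}\label{T.Psi}
Given a test function~$G$ and $\ep>0$, there are a constant~$C$ and $C^2$~functions $\Psi=\Psi_h$ on the real space $L^2(M)$ such that
\begin{equation}\label{hyp}
\Psi\geq-C\,,\qquad\|\nabla\Psi(v)\|\leq C(1+\|v\|)\,,\qquad\nabla^2\Psi(v)\geq \mathsf K(v)\,,
\end{equation}
where the symmetric operator $\mathsf K(v)$ depends continuously on~$v$ and has Hilbert--Schmidt norm at most~$C$. Moreover, $\Psi(0)=\int G\,d\nuB$, and every admissible sequence, whatever the value of~$N$, satisfies
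\[
\limsup\Big|\Psi(u)-\int G\,d\nu_u'\Big|\leq\ep\,.
\]
\end{theorem}

By linearity we may assume that $G=\cos(L+\vartheta)$, with $L(w)=\sum c_iw(y_i)$. We put $\widehat L(\xi):=\sum c_ie^{iy_i\cdot\xi/|\xi|}$. The average $\si^2$ of $|\widehat L|^2$ over the unit circle is the variance of~$L$ under~$\nuB$. We work in one chart at a time.

\subsection{Decomposition into directions}

Let $D\Subset D'\Subset D''$ be small concentric geodesic disks, and let $y(\theta)$ parametrize $\partial D''$ by arc length. Set
\[
\Phi(x,\theta):=h\La_0\dist_{g_0}(x,y(\theta))\,,\qquad x\in D'\,.
\]
This differs from $\dist_g(x,y(\theta))$ by $O(h^{1-(n+C)\de})$ in~$C^n$, for every~$n$. Since $\de$ is small, $\Phi$~converges with as many derivatives as the standard $L^2$ estimates below require, and one can integrate by parts any number of times at the scale~$h^{1/2}$. Each pair $(\theta,p)$ labels the geodesic $\{x:-\partial_\theta\Phi(x,\theta)=p\}$.

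\begin{lemma}\label{L.rep}
There are a smooth nonvanishing amplitude~$A$, a cutoff $\chi\in C_c^\infty(D')$ and a compactly supported symbol $\mathsf k(\theta,p)$ such that the operators
\[
Ef(x):=h^{-1/2}\int e^{i\Phi(x,\theta)/h}A(x,\theta)f(\theta)\,d\theta\,,\qquad B:=\Op(\mathsf k)E^*\chi
\]
are uniformly bounded in~$L^2$, and $u=EBu+o(1)$ in $L^2(D)$ for every admissible sequence.
\end{lemma}

\begin{proof}
The Hadamard parametrix for $\De_{g_0}+\La_0^2$ on~$D''$ has norm $O(h)$ in~$L^2$. Off the diagonal its kernel is $h^{1/2}e^{i\Phi/h}(A+o(1))$. By Green's formula and~\eqref{quasi}, $u$ is given on~$D'$, up to $o(1)$, by an integral of its Cauchy data over~$\partial D''$. The geodesics that meet $D'$ are transverse to~$\partial D''$, so by nonstationary phase we may apply to the data a cutoff $\chi'(hD_\theta)$ supported in $(-1,1)$. They are then bounded in~$L^2$ by the hyperbolic energy estimate. The normal derivative of~$\Phi$ is $(1-|\partial_\theta\Phi|^2)^{1/2}+o(1)$, so $u=E\tilde f+o(1)$ on~$D'$ with
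\[
\tilde f:=\chi'(hD_\theta)\big(h\partial_nu-i(1-h^2D_\theta^2)^{1/2}u\big)\,.
\]
Take $\chi\geq0$ equal to~1 near~$\overline D$. Then $E^*\chi E$ is a semiclassical pseudodifferential operator. Its symbol is a positively weighted integral of~$\chi$ along the geodesic $(\theta,p)$. Let $\mathsf k$ be its inverse near the set of geodesics that meet~$\overline D$. Then $Bu=\tilde f+o(1)$ microlocally near this set, which proves the lemma.
\end{proof}

Divide a half circle of directions into arcs~$\tau$ of small length~$\al$. Let $0\leq\chi_\tau\leq1$ be rescaled translates of a fixed bump, each supported in the interior of~$\tau$ and equal to~1 on a proportion $1-\ep'$ of it. Let $E_\tau$ be the operator~$E$ with its amplitude multiplied by $(\widehat L\chi_\tau)(\nabla_x\Phi)$, and define
\[
y_\tau(v):=2\operatorname{Re}E_\tau Bv\,,\qquad v\in L^2(M)\,.
\]
Let $M_\tau$ be the semiclassical Fourier multiplier with symbol $\widehat L(\xi)(\chi_\tau(\xi)+\chi_\tau(-\xi))$, cut off to a large annulus. Take $\chi_0\in C_c^\infty(D)$ equal to~1 near the support of~$\psi$. Since $u$ is real and microlocalized on the unit cosphere bundle, an admissible sequence satisfies
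\begin{equation}\label{mult}
y_\tau(u)=M_\tau(\chi_0u)+o(1)\,,\qquad L(u_x)=\widehat L(hD)(\chi_0u)(x)+o(1)
\end{equation}
in $L^2(\psi\,dx)$.

If $\tau\neq\tau'$, the phases $\Phi(x,\theta)\pm\Phi(x,\theta')$ have a nondegenerate mixed Hessian in $x$ and $(\theta,\theta')$ on the support of the amplitudes. By H\"ormander's $L^2$ theorem~\cite{Hor}, the maps
\begin{equation}\label{bil}
f\otimes f'\mapsto E_\tau f\cdot E_{\tau'}f'\,,\qquad f\otimes\overline{f'}\mapsto E_\tau f\cdot\overline{E_{\tau'}f'}
\end{equation}
extend to operators from $L^2(d\theta\,d\theta')$ to $L^2(D)$ that are bounded uniformly in~$h$. This is special to dimension two.

Let $\langle\cdot\rangle$ denote the average with respect to $\psi\,dx$. We call a quantity {\em negligible}\/ if its upper limit as $h\to0$ tends to zero when $\al\to0$ and then $\ep'\to0$, uniformly over admissible sequences.

\begin{lemma}\label{L.Lind}
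With $y_\tau:=y_\tau(u)$, the following are negligible:
\[
\Big\langle\Big|\sum_\tau y_\tau-L(u_x)\Big|^2\Big\rangle\,,\qquad
\sum_\tau\big\langle\min(y_\tau^2,|y_\tau|^3)\big\rangle\,,\qquad
\Big\langle\Big|\sum_\tau y_\tau^2-\si^2\Big|\Big\rangle\,.
\]
\end{lemma}

\begin{proof}
The first claim follows from~\eqref{mult} and Theorem~\ref{T.tubes}(1). For the same reason, $\langle y_\tau^2\rangle\to\si_\tau^2$ for some constants with $\sum\si_\tau^2=\si^2+O(\ep')$.

For the second claim we use a Carleson--Sj\"olin argument, in the spirit of~\cite{BS}. Expand $f:=Bu=\sum f_ze'_z$ in a Parseval frame of wave packets of width~$h^{1/2}$ on the circle, indexed by points $z=(\theta_z,p_z)$. Given $\ep_1>0$, let $r_0$ be as in Theorem~\ref{T.tubes}(2), and put $\be:=\ga/10$. Call a dyadic square of side $r\in[h^{1/2-\be},r_0]$ in the $(\theta,p)$ plane heavy if the sum of $|f_z|^2$ over it exceeds $r^{1+\ga/2}$. Write $f=f'+f''$, where $f''$ collects the indices that lie in some heavy square.

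By nonstationary phase, $\langle Be_b,e'_z\rangle=O(h^\infty)$ unless $v_b$ is within $h^{1/2-\be}$ of a vector tangent to the geodesic~$z$ in~$D'$. The $O(r^{-1-\ga/2})$ heavy squares of side~$r$ thus correspond to at most $r^{-1-\ga}$ tubes of width~$r$, if $r_0$ is small. As $B$ is bounded, Theorem~\ref{T.tubes}(2) gives $\limsup\|f''\|^2\lesssim\ep_1$.

Split $f'=\sum f_I$ according to the arc~$I$ of length~$\al$ that contains~$\theta_z$. Then $(Ef_I)^2=\mathcal E(f_I\otimes f_I)$, where $\mathcal E$ has kernel $h^{-1}e^{i(\Phi(x,\theta)+\Phi(x,\theta'))/h}A(x,\theta)A(x,\theta')$. This phase is smooth and nondegenerate in the variable $\zeta:=(\theta+\theta',(\theta-\theta')^2)$. Hence, as in~\cite{Hor}, the kernel of $\mathcal E^*\chi\mathcal E$ is $O(h^{-2}(1+|\zeta-\tilde\zeta|/h)^{-3})$. Schur's test gives
\[
\|\mathcal EH\|_{L^2(D)}^2\lesssim\iint\frac{|H(\theta,\theta')|^2}{|\theta-\theta'|+h^{1/2}}\,d\theta\,d\theta'
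\]
for $H$ supported near $I\times I$. Now $Ee'_z(x)=O(h^\infty)$ unless $|\partial_\theta\Phi(x,\theta_z)+p_z|\leq h^{1/2-\be}$. So in $f_I\otimes f_I$ we need only keep the pairs with $|p_z-p_{z'}|\lesssim|\theta_z-\theta_{z'}|+h^{1/2-\be}$. Summing over these pairs, none of which involves a heavy square, we find for $\al\ll r_0$ that
\[
\sum_I\|Ef_I\|_{L^4(D)}^4\lesssim\sum_{z,z'}\frac{|f_z|^2|f_{z'}|^2}{|\theta_z-\theta_{z'}|+h^{1/2}}+o(1)\lesssim\al^{\ga/2}+o(1)\,.
\]
Here the closest pairs contribute $h^{-1/2}h^{(1/2-\be)(1+\ga/2)}=o(1)$.

The multipliers $M_\tau$ have disjoint supports and kernels bounded in~$L^1$. By interpolation, $\sum_\tau\|M_\tau w\|_{L^4}^4\leq C_{\ep'}\|w\|_{L^4}^4$. For given $x$ and~$\tau$, $M_\tau(\chi_0Ef_I)(x)$ is $o(1)$ except for $O(1)$ arcs~$I$. Therefore
\[
\sum_\tau\|M_\tau(\chi_0Ef')\|_{L^4}^4\leq C_{\ep'}\al^{\ga/2}+o(1)\,,\qquad\sum_\tau\|M_\tau(\chi_0Ef'')\|_{L^2}^2\lesssim\ep_1+o(1)\,.
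\]
The sum $\sum_\tau\|M_\tau(\chi_0Ef')\|_{L^2}^2$ is bounded, and $\min(|a+b|^2,|a+b|^3)\lesssim|a|^3+|b|^2$. The second claim follows by the Cauchy--Schwarz inequality, since $\ep_1$ is arbitrary.

For the third claim we first show that
\begin{equation}\label{pair}
\langle y_\tau^2y_{\tau'}^2\rangle\to\si_\tau^2\si_{\tau'}^2\qquad\text{if }\tau\neq\tau'\,.
\end{equation}
When the product is expanded, all the terms but $4|E_\tau f|^2|E_{\tau'}f|^2$ have nonstationary phase in~$x$. Let $\mathsf m$ be a semiclassical measure of~$f$, and let $\mathsf n(x,\theta)$ be the distribution $2\pi|A|^2\,\mathsf m(\theta,-\partial_\theta\Phi)$, with the limiting phase. For symbols~$a$ supported over~$D$, computing the symbol of $E^*\Op(a)E$ gives
\[
\langle\Op(a)Ef,Ef\rangle\to\iint a(x,\nabla_x\Phi)\,\mathsf n(x,\theta)\,d\theta\,dx\,.
\]
By Theorem~\ref{T.tubes}(1), $\mathsf n(x,\theta)\,d\theta$ is therefore the normalized angular measure of the direction $\nabla_x\Phi$. If $\mathcal E'$ is the first operator in~\eqref{bil}, then $\mathcal E'^*\psi\mathcal E'$ is pseudodifferential in $(\theta,\theta')$, and $f\otimes f$ has semiclassical measure $\mathsf m\otimes\mathsf m$. The same computation now gives
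\[
\int\psi|E_\tau f|^2|E_{\tau'}f|^2dx\to\int\psi(x)\prod_{\tilde\tau\in\{\tau,\tau'\}}\Big(\int|\widehat L\chi_{\tilde\tau}|^2(\nabla_x\Phi)\,\mathsf n(x,\theta)\,d\theta\Big)dx\,.
\]
The inner integrals equal $\si_\tau^2/2$ and $\si_{\tau'}^2/2$, which proves~\eqref{pair}.

Finally, let $Z:=\sum_\tau y_\tau^21_{\{|y_\tau|\leq1\}}$. By the second claim, both $\langle|Z-\sum y_\tau^2|\rangle$ and the diagonal terms of $\langle Z^2\rangle$ are negligible. By~\eqref{pair}, the off-diagonal terms add up to at most $(\sum\si_\tau^2)^2+o(1)$. So the variance of~$Z$ is negligible, and the third claim follows.
\end{proof}

\subsection{Proof of Theorem~\ref{T.Psi}}

The construction is modeled on McLeish's central limit theorem for martingales~\cite{McLeish}. Separate convexity plays the role of the martingale property, much as it does in compensated compactness~\cite{Muller}.

For a vector $y=(y_\tau)$ write $Y:=\sum y_\tau$ and $S:=\sum y_\tau^2$. Let $\chi_1$ be a smooth function equal to~1 for $S\leq\si^2+2$ and to~0 for $S\geq\si^2+3$, and put
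\[
F(Y,S):=\cos(Y+\vartheta)\,e^{(S-\si^2)/2}\chi_1(S)\,.
\]
Then
\[
\partial_{y_\tau}^2F=(F_{YY}+2F_S)+4y_\tau F_{YS}+4y_\tau^2F_{SS}\geq-C_11_{\{S\geq\si^2+2\}}-C_1\min(|y_\tau|,1)\,,
\]
where $C_1$ only depends on~$\si$. Let $F_1$ be a smooth convex function that vanishes for $S\leq\si^2+1$ and has slope~$C_1$ for $S\geq\si^2+2$. Let $F_2''(t)=C_1\min(|t|,1)$ with $F_2(0)=F_2'(0)=0$. The function
\[
\mathsf b(y):=F(Y,S)+F_1(S)+\sum_\tau F_2(y_\tau)
\]
is bounded below, has bounded second derivatives, and is convex in each variable separately. We define
\[
\Psi(v):=\sum_\psi\int\psi\;\mathsf b\big(y(v)\big)\,dx\,.
\]

Clearly $\Psi(0)=e^{-\si^2/2}\cos\vartheta=\int G\,d\nuB$. Also,
\[
|\mathsf b(y)-\cos(Y+\vartheta)|\lesssim|S-\si^2|+\sum_\tau\min(y_\tau^2,|y_\tau|^3)
\]
with a constant that only depends on~$\si$. By Lemma~\ref{L.Lind}, the last assertion of the theorem holds if $\ep'$ and then~$\al$ are small enough. We fix them.

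The first two bounds in~\eqref{hyp} hold because $v\mapsto y_\tau(v)$ is uniformly bounded in~$L^2$. The Hessian of~$\Psi$ at~$v$ is the sum of the forms
\[
w\mapsto\int\psi\,(\partial_\tau\partial_{\tau'}\mathsf b)(y(v))\;y_\tau(w)\,y_{\tau'}(w)\,dx\,.
\]
Those with $\tau=\tau'$ are nonnegative. For $\tau\neq\tau'$ we get forms in~$Bw$ whose kernels are the images of the bounded function $\psi\,\partial_\tau\partial_{\tau'}\mathsf b$ under the transposes of the operators~\eqref{bil}. These kernels are bounded in $L^2(d\theta\,d\theta')$, which is the Hilbert--Schmidt bound we need. \qed

\section{A topological Jensen inequality}\label{S.Jensen}

A convex function cannot be much smaller than its value at the origin on a large orthonormal set, because the barycenter of the set is close to~0. We now show that this remains true under~\eqref{hyp} for continuous families with enough parameters.

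\begin{theorem}\label{T.Jensen}
Given $C,\ep>0$, there are a prime~$p$ and an integer~$N$ with the following property. Let $\Psi$ satisfy~\eqref{hyp}. For $z\in\mathbb S^{2N-1}\subset\mathbb C^N$, let $\cU(z)$ be the eigenspace of the $j$-th eigenvalue of a metric that depends continuously on~$z$. Assume that $|\langle v,v'\rangle|\leq1/(2p)$ for all unit vectors $v\in\cU(z)$ and $v'\in\cU(z')$ with $|z-z'|\geq1/p$. Then
\[
\Psi(v)\geq\Psi(0)-\ep
\]
for some~$z$ and some unit vector $v\in\cU(z)$.
\end{theorem}

Recall that the index of a free $\ZZ_p$-space is the least~$n$ for which it maps equivariantly to the join of $n+1$ copies of~$\ZZ_p$. An equivariant map cannot lower the index. A free complex of dimension~$n$ has index at most~$n$, and an $(n-1)$-connected space has index at least~$n$ \cite[Section~6.2]{Mat}. By taking joins of maps, the index of a union of two invariant open subsets of a metric space is at most one plus the sum of their indices.

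Choose $\La>0$ such that $\La a^4-C(a+a^2)\geq-\ep/4$ for all $a\geq0$, and a prime $p\geq8\La/\ep$. Let $\cF_k$ be the space of $p$-tuples of $k$-dimensional subspaces of $L^2(M)$ such that $\Psi<\Psi(0)-\ep$ on all their unit vectors, and $|\langle v,v'\rangle|<1/p$ for unit vectors of different members. Cyclic permutation is a free action of~$\ZZ_p$ on~$\cF_k$.

\begin{lemma}\label{L.index}
A compact invariant subset of~$\cF_k$ has index at most $n_k:=\lceil p(2Ck/\ep)^2\rceil$.
\end{lemma}

\begin{proof}
We use a Morse-theoretic argument of the type introduced by Andreotti and Frankel~\cite{AF}. After an orthogonal projection, we may assume that all the subspaces lie in a finite dimensional space~$H$. The group $\mathsf G:=\mathrm O(k)^p\rtimes\ZZ_p$ acts on $p$-tuples of linear maps $A_i:\RR^k\to H$. Let $\xi$ be uniformly distributed on the unit sphere of~$\RR^k$, and consider the invariant function
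\[
\Xi:=\frac1p\sum_i\EE\Big[\Psi(A_i\xi)+\frac\ep4\|A_i\xi\|^2\Big]+\La k\tr\mathsf R^2\,,\qquad\mathsf R:=\frac1{pk}\sum_iA_iA_i^*\,.
\]
It is proper and bounded below. Its last term is convex, being a multiple of the fourth power of a Schatten norm. The Hessian of the $i$-th expectation is at least $\ep/(2k)$ plus an operator of Hilbert--Schmidt norm at most~$C$. So the Hessian of~$\Xi$ has at most $n_k$ nonpositive eigenvalues at each point.

If the $A_i$ are isometries onto the members of an element of~$\cF_k$, then $k\tr\mathsf R^2\leq2/p$, so $\Xi<\Psi(0)-\ep/2$. If instead the $A_i$ all agree modulo $\mathrm O(k)$, then $\mathsf R$ has rank at most~$k$. With $a^2:=\tr\mathsf R$, we then get
\[
\Xi\geq\Psi(0)-C(a+a^2)+\La a^4\geq\Psi(0)-\ep/4\,.
\]

Invariant functions with nondegenerate critical orbits are dense~\cite{Was}. Take one that is $C^2$-close to~$\Xi$, and let $Z$ be a regular sublevel set at a height close to $\Psi(0)-3\ep/8$. Then $\ZZ_p$ acts freely on $Z/\mathrm O(k)^p$, and our compact set maps equivariantly into this quotient. By equivariant Morse theory~\cite{Was}, $Z$~is $\mathsf G$-homotopy equivalent to a space built by attaching disk bundles over critical orbits, of rank at most~$n_k$. Quotients of disks by compact linear groups are triangulable, so $Z/\mathsf G$ has the homotopy type of a complex of dimension at most~$n_k$. The covering $Z/\mathrm O(k)^p\to Z/\mathsf G$ is thus pulled back from such a complex, and its total space has index at most~$n_k$.
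\end{proof}

\begin{proof}[Proof of Theorem~\ref{T.Jensen}]
Suppose that $\Psi<\Psi(0)-\ep$ on the unit vectors of all the $\cU(z)$. We shall bound~$N$ in terms of $C$ and~$\ep$.

If $\dim\cU(z)>p$, the Stiefel manifold of orthonormal $p$-frames in $\cU(z)$ is $(\dim\cU(z)-p-1)$-connected and maps equivariantly to~$\cF_1$. By Lemma~\ref{L.index}, $\dim\cU(z)\leq m:=n_1+p$ for all~$z$.

For each $z_0$, let $I(z_0)\ni j$ be the interval of indices of the eigenvalues that coincide with the $j$-th one. At most $m^2$ intervals occur. For $z$ near~$z_0$, the span $\cU_I(z)$ of the eigenfunctions with indices in $I=I(z_0)$ is well defined and continuous. Choose a neighborhood of~$z_0$, of radius less than $1/p$, on which the unit vectors of $\cU_I(z)$ satisfy $\Psi<\Psi(0)-\ep$ and are within $1/(5p)$ of unit vectors of $\cU(z_0)$. Let $O_I$ be the union of these neighborhoods over all $z_0$ with $I(z_0)=I$, and let $\chi=(\chi_I)$ be a partition of unity subordinate to this cover.

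Let $\ZZ_p$ act on the sphere by multiplication by $\zeta:=e^{2\pi i/p}$. Distinct points of an orbit are at least $4/p$ apart. Hence $z\mapsto(\cU_I(\zeta^iz))_i$ maps the closure of the invariant open set
\[
\{z:\chi_I(\zeta^iz)>0\text{ for all }i\}
\]
equivariantly into $\cF_{\#I}$. This set has index at most~$n_m$.

The rest of the sphere lies in the invariant open set where the vectors $\chi(\zeta^iz)$ are not all equal. Subtracting their mean and normalizing, we map this set equivariantly to a sphere of dimension less than $pm^2$ with a free action. Altogether,
\[
2N-1\leq pm^2+m^2(n_m+1)\,.
\]
Any larger $N$ has the required property.
\end{proof}

\section{Proof of Theorem~\ref{T.main}}\label{S.proof}

Fix a distance that induces the weak convergence of probability measures on $C^\infty(\RR^2)$. Let $\mathcal O_n\subset\cG$ be the set of metrics that have a simple eigenvalue larger than~$n$ with a normalized eigenfunction~$u$ such that $\dist(\nu_u,\nuB)<1/n$. Simple eigenpairs depend continuously on the metric, so $\mathcal O_n$ is open. By Baire's theorem, it suffices to prove the following.

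\begin{lemma}\label{L.dense}
For any $g\in\cG$ and any $l$ and~$n$, there are metrics in~$\mathcal O_n$ that are conformal to~$g$ and arbitrarily close to it in~$C^l$.
\end{lemma}

\begin{proof}
Take $\de<1/(l+5)$ in Section~\ref{S.packets}, so that $g_s\to g$ in~$C^l$.

Let $\mathcal P$ be the set of translation invariant probability measures on the solutions of~\eqref{Helm} with $\int w(0)^2\leq1$. It is convex, and it is compact by elliptic estimates. The same estimates show that the laws $\nu'_u$ of an admissible sequence are tight. Their limits belong to~$\mathcal P$, because translating $u_x$ amounts, up to $o(1)$, to moving $x$ by $O(h)$. Let $\mathcal K\subset\mathcal P$ be the closure of the set of all these limits. We claim that $\nuB\in\mathcal K$.

Let $G$ be a test function and $\ep>0$. Take $\Psi$ and~$C$ from Theorem~\ref{T.Psi}, and then $p$ and~$N$ from Theorem~\ref{T.Jensen}. By Corollary~\ref{C.orth} and compactness, for each fixed $\varrho\in(0,\varrho_N]$ the spaces $\cU(z):=\cU_{\varrho z}$ satisfy the hypothesis of Theorem~\ref{T.Jensen} when $h$ is small. So they also do when $\varrho=\varrho(h)$ tends to zero slowly enough. We obtain an admissible sequence with $\Psi(u)\geq\Psi(0)-\ep$, and hence
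\[
\liminf\int G\,d\nu'_u\geq\int G\,d\nuB-2\ep\,.
\]
Thus $\sup_{\nu\in\mathcal K}\int G\,d\nu\geq\int G\,d\nuB$ for every test function.

Test functions separate the points of~$\mathcal P$, so they define its topology. By the Hahn--Banach theorem, $\nuB$ lies in the closed convex hull of~$\mathcal K$. Now $\nuB$ is ergodic, since its spectral measure has no atoms~\cite{NS}, so it is an extreme point of~$\mathcal P$. Milman's converse to the Krein--Milman theorem gives $\nuB\in\mathcal K$.

Up to $o(1)$, the local law $\nu_u$ is the average of $\nu'_u$ over~$\mathrm O(2)$, and $\nuB$ is invariant under this group. So there are arbitrarily small~$h$, parameters~$s$ and eigenfunctions $u\in\cU_s$ with $\dist(\nu_u,\nuB)<1/n$.

It remains to make the eigenvalue simple. Suppose that $v\in\cU_s$ vanishes on the nodal set of~$u$. On a nodal domain of~$u$, it is a Dirichlet eigenfunction with the same eigenvalue as the ground state~$u$. It is therefore a multiple of~$u$ there, and everywhere by unique continuation. Hence there are finitely many zeros $x_i$ of~$u$ such that the form $\sum v(x_i)^2$ on~$\cU_s$ has kernel~$\RR u$. If $V$ is a smooth approximation of $\sum\de_{x_i}$, the lowest eigenvalue of the form $\int Vv^2$ on~$\cU_s$ is simple, with an eigenvector close to~$u$. By first order perturbation theory, for small $t>0$ the metric $(1+tV)g_s$ has a simple eigenvalue whose eigenfunction is as close to~$u$ as we wish. This metric belongs to~$\mathcal O_n$.
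\end{proof}

\section{Applications to inverse localization, nodal sets and critical points}\label{S.appl}

In this section $g$ and $u_n$ are as in Theorem~\ref{T.main}.

\begin{proof}[Proof of Theorem~\ref{T.IL}]
The support of~$\nuB$ is the closure of the set of Fourier transforms of Hermitian $L^2$ densities on the unit circle~\cite{NS}. By~\cite[Theorem~3.1]{EGP}, this is the space of all real solutions of~\eqref{Helm}. So the open set $O:=\{v:\|v-w\|_{C^l(B)}<\ep\}$ satisfies $\liminf\nu_{u_n}(O)\geq\nuB(O)>0$.
\end{proof}

Let $c_{\mathrm{NS}}>0$ be the Nazarov--Sodin constant~\cite{NS}, that is, the mean number of bounded nodal domains of the random wave per unit area. Gu and Yau~\cite{GY} have shown that the number of critical points tends to infinity on every closed orientable surface other than the torus. Along our sequence we obtain the order of growth predicted by the random wave model.

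\begin{theorem}\label{T.nodal}
The number $\mathcal N(u_n)$ of nodal domains of~$u_n$ satisfies
\[
\liminf_{n\to\infty}\frac{\mathcal N(u_n)}{\la_n}\geq c_{\mathrm{NS}}\operatorname{Area}(M,g)\,.
\]
For large~$n$, $u_n$ has at least $c\la_n$ nondegenerate local extrema. Its nodal set contains at least $c\la_n$ copies of any given finite nesting configuration of ovals, with $c>0$ depending on the configuration. Moreover, the mean value of $|u_n|$ tends to $\sqrt{2/\pi}$.
\end{theorem}

\begin{proof}
Let $\mathcal N_R(w)$ count the nodal domains of~$w$ that are compactly contained in the disk of radius~$R$ and on whose boundary $\nabla w\neq0$. This function is lower semicontinuous. A given nodal domain of~$u_n$ is counted in $\mathcal N_R((u_n)_{x,F})$ only for $x$ in a set of area at most $(\pi R^2+o(1))/\la_n$. Integrating over $(x,F)$, we get
\[
\liminf_{n\to\infty}\frac{\mathcal N(u_n)}{\la_n}\geq\frac{\operatorname{Area}(M,g)}{\pi R^2}\int\mathcal N_R\,d\nuB\,.
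\]
The first claim follows as $R\to\infty$. The same argument applies to any local feature that is stable under $C^2$-small perturbations and occurs for some solution of~\eqref{Helm}. This covers nondegenerate extrema and, by~\cite{SW}, all finite nesting configurations. Finally, $|u_n|$ is uniformly integrable because its mean square is~1, so its mean converges to that of the modulus of a standard Gaussian.
\end{proof}

\end{document}
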